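\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}
\def\H{\mathcal H}\def\L{\mathcal L}\def\E{\mathcal E}\def\V{\mathcal V}
\def\B{\mathcal B}\def\O{\mathcal O}\def\T{\mathcal T}
\def\e{\varepsilon}\def\dist{\mathrm{dist}}\def\tr{\mathrm{tr}\,}
\newtheorem*{thma}{Theorem A}
\newtheorem*{quest}{Question}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\title[Stable singularities in dimension three and higher]{Stable Singularities for Lagrangian Mean Curvature Flow in Dimension Three and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every complex dimension $n\geq 3$ we find closed Lagrangians, with arbitrarily small oscillation of the Lagrangian angle, whose mean curvature flow develops a finite time singularity modelled on two planes with $(n-1)$-dimensional intersection. The singularity survives all small Hamiltonian perturbations, and it does not arise from the mechanisms proposed by Joyce. We determine its rate and continue the flow through it to a special Lagrangian.
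\end{abstract}

\maketitle

\section{Introduction}

Mean curvature flow is one of the few general methods proposed for finding special Lagrangians (SLags) in a Calabi-Yau manifold. It preserves the Lagrangian condition \cite{smo}, and Thomas and Yau \cite{ty} conjectured that it carries a suitably stable Lagrangian to an SLag. Neves \cite{neves13} showed that, in complex dimension two, the Hamiltonian isotopy class of any embedded Lagrangian contains one whose flow becomes singular in finite time. The method therefore needs surgeries. The singularities which matter most are the {\em stable} ones, those which persist under all small perturbations of the initial condition.

Every tangent flow of a zero-Maslov flow is a union of SLag cones, whose Lagrangian angles may differ \cite{neves07}. Joyce \cite{joyce} gave a conjectural description of the flow with surgeries for immersed Lagrangians. It includes the pinching of Lawlor necks, the formation of other SLag cones, the collapse of whole components, and the opening of necks at double points of index one. He also predicted a stable singularity whose tangent flow is not an SLag \cite[Conjecture 3.33]{joyce}. This tangent flow consists of two planes meeting along a line, and the singularity is modelled on a translator of Joyce, Lee, and Tsui \cite{jlt}. It is caused by a holomorphic disc with a corner at a double point of index two. Such a disc obstructs Floer homology, which places the Lagrangian outside the scope of the programme.

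\begin{quest}
Can a tangent flow which is not an SLag occur stably when there is no double point of index two?
\end{quest}

For surfaces, Lotay, Schulze, and Sz\'ekelyhidi analysed neck pinches \cite{lss2}, and Sz\'ekelyhidi \cite{sz} proved that they occur stably, with arbitrarily small oscillation of the Lagrangian angle. He also showed that nondegenerate singularities of the kind predicted by Joyce require double points. Ancient flows asymptotic to two planes meeting along a line were studied in \cite{lss1,class}. In higher dimensions, Stolarski and Su \cite{ss} constructed singularities with precise dynamics for noncompact flows with symmetry.

We answer the question in every dimension $n\geq 3$, by means of a new kind of singularity.

\begin{thma}
Let $n\geq 3$ and $\delta>0$. There are a flat Calabi-Yau torus of complex dimension $n$ and a closed immersed Lagrangian $L$ in it, whose Lagrangian angle $\theta$ has oscillation less than $\delta$, such that the mean curvature flow $(L_t)$ starting at any sufficiently $C^\infty$-small Hamiltonian perturbation of $L$ has the following properties.
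\begin{itemize}
\item[i)] It becomes singular at a finite time $T$, at exactly one point $q$. The tangent flow at $(q,T)$ is a pair of multiplicity one planes, with Lagrangian angles $\theta_-<\theta_+$, whose intersection has dimension $n-1$.
\item[ii)] For every $t<T$, $L_t$ has exactly one self-intersection. It is a transverse double point with indices $0$ and $n$.
\item[iii)] Put $l(t)=\log\log\frac{1}{T-t}$. As $t\to T$, the distance from $q$ to the set $\{\theta=(\theta_-+\theta_+)/2\}\subset L_t$ is
$$(2+o(1))\sqrt{(T-t)\,l(t)}.$$
There are points $p_t\to q$ such that the dilations of the flow about $(p_t,t)$ by $\sqrt{l(t)/(T-t)}$ subconverge smoothly to the product of $\R^{n-2}$ with a nonflat unit speed translator in $\C^2$.
\item[iv)] The limit $L_T$ is a Lipschitz Lagrangian torus. The flow continues from it, is smooth for all $t>T$, and converges to a flat SLag as $t\to\infty$.
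\end{itemize}
\end{thma}

\begin{rmk}
\begin{enumerate}
\item[1)] By ii), there is never a double point of index one or two. So no neck can be opened before time $T$, and the singularity is not the one in \cite[Conjecture 3.33]{joyce}. A flow with surgeries for immersed Lagrangians has to allow for it, even when the oscillation of $\theta$ is tiny and the flow ends at a smooth SLag.
\item[2)] The Lagrangian $L$ is a torus with a handle $S^{n-1}\times[0,1]$ attached. At time $T$ the handle collapses and the double point disappears with it.
\item[3)] Two Lagrangian planes meeting along a hyperplane form a very degenerate pair, since $n-1$ of their characteristic angles vanish. The heart of the proof is that the flow drives all of these angles to zero together.
\item[4)] We use the function $\beta+2t\theta$ and self-expanders as in the second step of \cite{neves13}. Cutting off in $\theta$ to pass functions to the limit across the intersection of two planes comes from \cite{lss1}. The use of a double point as a point of density two appears in \cite{lss1,sz}. An iterated logarithm also governs the cusps of curve shortening flow \cite{av}.
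\item[5)] We do not identify the translator in iii); for the classification of such translators see \cite{class}. We also make no claim about the global Floer theory of $L$.
\end{enumerate}
\end{rmk}

\section{Preliminaries and sketch of proof}

\subsection{Preliminaries}\label{prelim}
Put $k=n-1$, write $z=x+iy=(z',z_n)\in\C^k\times\C$, and let $\langle z\rangle=(1+|z|^2)^{1/2}$. Fix $0<\alpha_0<\min\{1/10,\delta/4\}$. For $\alpha$ within $\alpha_0/10$ of $\alpha_0$, set
$$P_\pm=\R^k\times e^{\pm i\alpha}\R,\qquad X=P_++P_-.$$
We call $\R^k=P_+\cap P_-$ the {\em axis}, and we identify a plane with the orthogonal projection onto it.

Flows in a torus are lifted to $\C^n$. We allow translations, parabolic dilations, and unitary changes of coordinates; the last shift $\theta$ by a constant. All our flows satisfy
\begin{equation}\label{standing}
|\theta|\leq 2\alpha_0,\qquad \H^n(L_t\cap B_r(z))\leq K_0r^n(1+r)^n,
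\end{equation}
and the form $\sum_j x_jdy_j-y_jdx_j$ has a primitive $\beta$ on $L_t$ with values in a circle. In every sequence that we consider, the dilation factors tend to infinity, and so does the length of that circle. We have $H=J\nabla\theta$ and $\nabla\beta=Jz^\perp$. The coordinates, $\theta$, and (for a suitable choice of $\beta$) $\beta+2t\theta$ solve the heat equation along the flow \cite{neves07}. We write $\beta_p$ for the primitive obtained by taking $p$ as origin.

We use Huisken's monotonicity formula \cite{huisken}, weighted by subsolutions of the heat equation, and the compactness of Brakke flows \cite{ilmanen}. We also use the following facts.
\begin{itemize}
\item[(S1)] (White \cite{white}.) If smooth flows converge to a Brakke flow with Gaussian density at most one at some point, then they converge smoothly and with multiplicity one near that point. This holds up to the final time.
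\item[(S2)] An intrinsic ball of radius $r$ in $L_t$ has volume at least $cr^n$. This follows from the isoperimetric inequality and $\cos\theta\geq 1/2$, as in \cite[Lemma 7.1]{neves07}.
\item[(S3)] (\cite[Proposition 5.1]{neves07}.) If $H$ and $z^\perp$ tend to zero in $L^2_{loc}$, then a subsequence converges, together with $\theta$, to a finite sum of integral SLag cones.
\item[(S4)] If $L^i$ converges as Radon measures to a multiplicity one limit, then it converges as currents, because $\cos\theta\geq1/2$ prevents cancellation. By Reshetnyak's theorem it then converges as varifolds, and so $\theta$ converges as well.
\end{itemize}
A point $(p,T)$ is {\em regular} if the curvature is bounded near it for $t<T$.

\subsubsection{The rescaled flow}
The rescaled flow centered at $(q,T)$ is $\Sigma_\tau=e^{\tau/2}(L_{T-e^{-\tau}}-q)$. It has normal velocity $V=H+z^\perp/2$. Let $d\mu=(4\pi)^{-n/2}e^{-|z|^2/4}d\H^n$, let $\|\cdot\|$ be the norm of $L^2(\mu)$, and let $\L=\Delta-\frac12z\cdot\nabla$. Set
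$$\V=\|\langle z\rangle^3V\|^2,\qquad \E=\|\nabla\theta\|^2+\V,\qquad \|f\|_*=\|f\|+\|\nabla f\|+\|fV\|.$$
For every antisymmetric matrix $K$, the divergence theorem gives
\begin{align}
\int f\,Kz\cdot V\,d\mu&=-\int\nabla f\cdot Kz\,d\mu,\label{killing}\\
\int f^2\Big(\frac{|z|^2}{2}-n\Big)d\mu&=\int(2f\nabla f\cdot z+f^2V\cdot z)\,d\mu.\nonumber
\end{align}
The second identity implies
\begin{equation}\label{hardy}
\|\langle z\rangle f\|\leq C\|f\|_*.
\end{equation}
Since $\nabla\theta=-JV+\frac12Jz^\perp$, identity \eqref{killing} with $K=J$ yields
\begin{equation}\label{Ltheta}
\int f\L\theta\,d\mu=-\int\nabla f\cdot\nabla\theta\,d\mu=\int\Big(\nabla f\cdot JV+\frac12fJz\cdot V\Big)d\mu.
\end{equation}
Taking $f=\theta$ we obtain
\begin{equation}\label{HV}
\|\nabla\theta\|^2\leq C(\|V\|+\|V\|^2).
\end{equation}
Finally, for $\phi=\phi(z,\theta)$,
\begin{equation}\label{evol}
\frac{d}{d\tau}\int\phi\,d\mu=\int\big(D_z\phi\cdot V+\partial_\theta\phi\,\L\theta-\phi|V|^2\big)d\mu.
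\end{equation}
By \eqref{Ltheta} and $|\nabla\theta|\leq|V|+|z|$, the right-hand side is $O(\V^{1/2}+\V)$ if $\phi$ and its derivatives have quadratic growth. It is $O(\|V\|+\|V\|^2)$ if $\phi$ has compact support, and $O(\|\nabla\theta\|^2+\|V\|^2)$ if $\phi$ depends only on $\theta$.

\subsubsection{The self-expander}
Let $\Gamma\subset\C$ be the convex solution of $\vec k=z^\perp$ asymptotic to the rays through $e^{i\alpha}$ and $-e^{-i\alpha}$ (see \cite[Theorems C and D]{jlt}). It is unique, because the solutions are the geodesics of the negatively curved metric $e^{|z|^2}|dz|^2$. Parametrize it as $\gamma(s)$ by its tangent angle $s\in(-\alpha,\alpha)$, and put $m(s)=\frac12(|\gamma(s)|^2-|\gamma(0)|^2)$. Its curvature $\kappa$ satisfies
\begin{equation}\label{gamma}
\kappa=\kappa(0)e^{-m},\qquad\gamma'=e^{is}/\kappa,\qquad\gamma=e^{is}\kappa\,(m'+i).
\end{equation}
We set $X_t=\R^k\times\sqrt{2t}\,(\Gamma\cup-\Gamma)$ for $t>0$, and $X_t=X$ for $t\leq0$.

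\subsubsection{Definition of $L^\e$}\label{defL}
Take $\alpha=\alpha_0$. Let $M$ be the quotient of $\C^n$ by the lattice $10\Z^{2k}\times R_0(\Z e^{i\alpha}+\Z e^{-i\alpha})$, where $R_0\sin2\alpha\geq10$. Choose a smooth function $u_1$ on $\R^k/10\Z^k$ with $u_1=1-|x'|^2/2$ for $|x'|\leq2$ and $u_1\leq-1$ elsewhere. Put $u=\e u_1$, $h=\sqrt2\,\e$, and
\begin{equation}\label{model}
N^\e=\Big\{\big(x'-is\nabla u(x'),\,\zeta\gamma(s)\big)\ :\ u(x')=h^2m(s)-\frac{\zeta^2}{2},\ \zeta\in\R\Big\}.
\end{equation}
For $2\leq|x_n|\leq3$, this Lagrangian is exponentially close to the two tori
$$\{y'=\mp\alpha\nabla u(x'),\ z_n\in e^{\pm i\alpha}\R\}.$$
We join it to them by cutting off its potential, and call the result $L^\e\subset M$. The properties of $L^\e$ are collected in Lemma \ref{initial}.

\subsection{Sketch of Proof}
The slice of $L^\e$ over $x'$ resembles a cross where $u>0$ and a self-expander where $u<0$. The two regions meet along a sphere, the {\em front}. Near the front, $L^\e$ resembles the product of $\R^{n-2}$ with a Joyce-Lee-Tsui translator. The front moves inwards, towards the double point at the origin. After rescaling, the flow is close to two planes on which $y'\approx\theta Ax'$, for a small positive definite matrix $A$.

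\smallskip
\noindent{\bf First step:} We show that these planes move at a speed of order $\E$. Up to small errors, their velocity is an integral over the set where $\theta$ passes from one plane to the other.

\smallskip
\noindent{\bf Second step:} We show that the flow is regular wherever the two sheets are at different heights $y'$. We also show that the expanders cannot be left behind: the front has to advance. In the rescaled flow it lies at $x'\cdot Ax'=2$.

\smallskip
\noindent{\bf Third step:} The Gaussian weight sees only the nearest part of the front, which lies in the direction of the largest eigenvalue of $A$. Hence, to leading order, only that eigenvalue decreases. So $A$ becomes round and tends to zero.

\subsection{Organization}
The three steps occupy Sections \ref{first}, \ref{second}, and \ref{third}. Theorem A is proved in Section \ref{last}, and the Appendix deals with the initial condition.

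\section{First Step: Lagrangians close to two planes}\label{first}

\subsection{Setup}
Let $\B=\{|\theta|\leq\alpha_0/4\}$. Fix a smooth nondecreasing function $\chi_+(\theta)$ which is $0$ below $\B$ and $1$ above it, and put $\chi_-=1-\chi_+$. For a time slice $\Sigma$ of a rescaled flow, set
$$G_\pm=\frac12\int\chi_\pm\,z\otimes z\,d\mu,\qquad w=\beta-2\theta.$$
Note that $G_\pm=P_\pm$ for $X$, and that $\nabla w=2JV$. When $\Sigma$ is close to $X$, there are unique bounded $n\times n$ matrices $B,D$ such that every component of
$$v=y-Bx-\theta Dx$$
is orthogonal in $L^2(\mu)$ to all the functions $x_j$ and $\theta x_j$. We write $D_j$ for the rows of $D$.

\subsection{Main results}

\begin{prop}\label{static}
There are a neighbourhood $\O$ of $X$, in the sense of Radon measures, and constants $c_0,C>0$ such that the following hold whenever $\Sigma\in\O$ and $\|V\|\leq c_0$. Put $\E_0=\|\nabla\theta\|^2+\|V\|^2\leq\E$.
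\begin{itemize}
\item[i)] $\int_\B\langle z\rangle^2d\mu\leq C\E_0$.
\item[ii)] There are constants $\theta_\pm$ and $w_\pm$ with
\begin{gather*}
\int\chi_\pm\big(|\theta-\theta_\pm|^2+\min\{|w-w_\pm|^2,1\}\big)d\mu\leq C\E_0,\\
\|\nabla\theta\|^2=(\theta_+-\theta_-)\int\chi_+'|\nabla\theta|^2d\mu+O(\E_0^{1/2}\|V\|).
\end{gather*}
\item[iii)] $\|v_j\|_*\leq C(|D_j|\,\|\nabla\theta\|+\V^{1/2})$.
\item[iv)] The graphs $\Pi_\pm$ of $B+\theta_\pm D$ satisfy
$$\int\chi_\pm\big(|T_z\Sigma-\Pi_\pm|^2+|\Pi_\pm^\perp z|^2\big)\langle z\rangle^{-2}d\mu\leq C\E.$$
\item[v)] For every $\phi(z,\theta)$,
$$\Big|\int_\Sigma\phi\,d\mu-\sum_\pm\int_{\Pi_\pm}\phi(z,\theta_\pm)\,d\mu\Big|\leq C\|\phi\|_{C^1}\E^{1/2}.$$
In particular $|\mu(\Sigma)-2|\leq C\E^{1/2}$ and $|G_\pm-\Pi_\pm|\leq C\E^{1/4}$.
\end{itemize}
\end{prop}

By iv), $\Pi_\pm$ is within $C\E^{1/2}$ of a Lagrangian plane with angle $\theta_\pm$.

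\begin{cor}\label{drift}
If $\Sigma_\tau\in\O$, then $|dG_\pm/d\tau|\leq C\E$. If also $\|V\|\leq c_0$, then for every fixed symmetric matrix $S$,
$$\frac{d}{d\tau}\tr(SG_\pm)=-\int\nabla\chi_\pm\cdot[S,\Pi_\pm]z\,d\mu+O\big((\E\V)^{1/2}\big).$$
\end{cor}
\begin{proof}
Apply \eqref{evol} to $\phi=\frac12\chi_\pm z\cdot Sz$. If $\|V\|>c_0$, the result is $O(\V)$. Otherwise, \eqref{Ltheta} and Proposition \ref{static} i) show that the last two terms of \eqref{evol} are $O((\E\V)^{1/2})$.

The matrix $K=[S,\Pi_\pm]$ is antisymmetric and $\Pi_\pm^\perp(S-K)\Pi_\pm=0$. Hence
$$|((S-K)z)^\perp|\leq C\big(|T_z\Sigma-\Pi_\pm|\,|z|+|z^\perp|\big).$$
By iv) we can replace $S$ with $K$ in the first term of \eqref{evol}, with an error $O((\E\V)^{1/2})$. The formula now follows from \eqref{killing}, and the bound follows from i).
\end{proof}

\begin{lemm}\label{cone}
For every $\nu>0$ there is a neighbourhood $\O_\nu$ of $X$ with the following property. If $\Sigma_\sigma\in\O_\nu$ for $\tau-s\leq\sigma\leq\tau$, where $s\geq1$, then every $z\in\B\subset\Sigma_\tau$ with $\langle z\rangle^2\leq e^s$ satisfies $\dist(z,\R^k)\leq\nu\langle z\rangle$.
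\end{lemm}
\begin{proof}
Regard $\Sigma_\tau$ as $L_{-1}$ and put $r=c\langle z\rangle$, with $c$ small. Apply the monotonicity formula centered at $(z,-1)$, from time $-1-r^2$, to the subsolutions $(\alpha_0/2\pm\theta)_+$. After rescaling, the center and the scale of the kernel lie in a compact set which depends only on $c$. So if $\O_\nu$ is small, then
$$\alpha_0/4\leq2\alpha_0\exp\big(-\dist(z,P_\pm)^2/4r^2\big)+\alpha_0/8.$$
Therefore $\dist(z,\R^k)\leq Cc\langle z\rangle$, with $C$ independent of $c$.
\end{proof}

\subsection{Proof of Proposition \ref{static}}

\begin{lemm}\label{compact}
Suppose that $\Sigma^i\to X$, $\|V\|\to0$, and $\|f_i\|_*\leq C$. After passing to a subsequence, there are $f_\pm\in L^2(P_\pm,\mu)$ such that
$$\int_{\Sigma^i}\phi(z,\theta,f_i)\,d\mu\longrightarrow\sum_\pm\int_{P_\pm}\phi(z,\pm\alpha,f_\pm)\,d\mu$$
for every continuous $\phi$ of at most quadratic growth. If moreover
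$$\int(\nabla f_i\cdot\nabla g-cf_ig)\,d\mu=o(\|g\|_*)$$
uniformly in $g$, then $\L f_\pm+cf_\pm=0$.
\end{lemm}
\begin{proof}
Since $|H|\leq|V|+|z|$, the Michael-Simon inequality \cite{ms} bounds $f_i^2$ in $L^{n/(n-1)}_{loc}$. Together with \eqref{hardy}, this makes $f_i^2$ uniformly integrable. By truncation we may therefore assume that the $f_i$ are bounded.

Let $\Pi^i\to P_+$ be any planes. Let $\psi$ be the product of $\chi_+$ and a cutoff function of $\dist(z,\Pi^i)$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\xi\in\Pi^i$, define
$$N[f](\xi)=\sum_{\Pi^iz=\xi}\pm\psi(z)f(z),$$
where the sign is that of the Jacobian of the projection. By Stokes' theorem, the total variation of $N[f]$ is at most the push-forward of $|\nabla(\psi f)|\,\H^n$.

By \eqref{HV} and (S4), $N[1]\to1$ in $L^1_{loc}$. The area formula then shows that the number of points of $\mathrm{supp}\,\psi$ over $\xi$ also tends to $1$ in $L^1_{loc}$. So, outside a set whose measure tends to zero, there is exactly one such point, $\psi=1$ there, and $f_i=N[f_i]$. The functions $N[f_i]$ are bounded in $BV_{loc}$, so a subsequence converges in $L^1_{loc}$. The same argument applies to $P_-$, and this proves the first claim.

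For the second claim take $g=\chi_\pm\varphi$ with $\varphi\in C_c^\infty(\C^n)$, and move the derivative from $f_i$ onto $\varphi$. The terms which contain $\nabla\chi_\pm$ or $H$ tend to zero by \eqref{HV}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{static}]
We first claim that
\begin{equation}\label{poincare}
\|g\|_*\leq C(\|\nabla g\|+\|gV\|)
\end{equation}
if $g$ is supported in $\{|\theta|\leq\alpha_0/2\}$, or if $g$ is orthogonal to $\chi_+$ and $\chi_-$. If not, Lemma \ref{compact} applied to $g/\|g\|$ gives a nonzero limit which is constant on each plane. Either hypothesis forces this limit to vanish.

Part i) follows from \eqref{hardy} and \eqref{poincare}, with $g$ a cutoff function of $\theta$.

For bounded $f$, choose constants $f_\pm$ so that $g=f-f_+\chi_+-f_-\chi_-$ is orthogonal to $\chi_\pm$. Then \eqref{poincare} and i) give
$$\int\chi_\pm|f-f_\pm|^2d\mu\leq C(\|\nabla f\|^2+\E_0).$$
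Take $f=\theta$ to obtain $\theta_\pm$. The corresponding $g$ has $\|g\|_*\leq C\E_0^{1/2}$, and inserting it in \eqref{Ltheta} gives the identity in ii). Next take $f=e^{i\sigma w}$, for those $\sigma\in[0,1]$ for which this is well defined. The average of $|e^{i\sigma d}-1|^2$ over these $\sigma$ is comparable to $\min\{|d|^2,1\}$, and this gives $w_\pm$.

For iii), use the equations $\L z+z/2=V$ and
$$(\L+\tfrac12)(\theta x_l)=\theta(\L+\tfrac12)x_l+2\nabla\theta\cdot\nabla x_l+x_l\L\theta.$$
Together with \eqref{Ltheta}, they show that
$$\Big|\int\big(\nabla v_j\cdot\nabla g-\tfrac12v_jg\big)d\mu\Big|\leq C\sigma\|g\|_*,\qquad\sigma=|D_j|\,\|\nabla\theta\|+\V^{1/2}.$$
Taking $g=v_j$ gives $\|v_j\|_*\leq C(\|v_j\|+\sigma)$. Suppose that $\sigma/\|v_j\|\to0$ along a sequence. Then $v_j/\|v_j\|$ has a nonzero limit which solves $\L f_\pm+f_\pm/2=0$, and is therefore linear on each plane. This contradicts the choice of $B$ and $D$.

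Part iv) follows from ii) and iii), because
$$y-(B+\theta_\pm D)x=v+(\theta-\theta_\pm)Dx.$$

For v), define $\psi$ and $N=N[1]$ as in Lemma \ref{compact}, using the plane $\Pi_+$. By iv), $\int|\nabla\psi|\,d\mu\leq C\E^{1/2}$. We may assume that $N=1$ on a set of Gaussian measure at least $1/2$. The Gaussian Poincar\'e inequality in $L^1$ then gives
$$\int_{\Pi_+}|N-1|\,d\mu\leq C\E^{1/2}.$$
By ii), iv), and the area formula, $\int\chi_+\phi\,d\mu$ differs from $\int_{\Pi_+}N\phi(\cdot,\theta_+)\,d\mu$ by at most $C\|\phi\|_{C^1}\E^{1/2}$. The same holds for $\Pi_-$. To estimate $G_\pm$, cut off $z\otimes z$ at radius $\E^{-1/8}$.
\end{proof}

\section{Second Step: Self-expanders and translators}\label{second}

In this section $(L^i_t)_{-1\leq t<0}$ is a sequence of smooth flows as in Section \ref{prelim}.

\subsection{Self-expanders}

\begin{prop}\label{zip}
Let $t^i_0\to t_0\in\R\cup\{+\infty\}$. Suppose that $L^i_{-1}\to X_{-1-t_0}$ and that, after adding a constant to $\beta$,
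$$W^i=\frac{\beta+2(t-t_0^i)\theta}{1+|t_0^i|}$$
tends to zero locally in measure on $L^i_{-1}$. Then $W^i\to0$ uniformly on compact subsets of $\C^n\times(-1,0]$. Along a subsequence, one of the following holds:
\begin{itemize}
\item {\em (closed)} $L^i_t\to X_{t-t_0}$ for all $t$;
\item {\em (open)} $t_0\geq-1$ and $L^i_t\to X$ for all $t$.
\end{itemize}
On compact subsets of $\C^n\times((-1,0]\setminus\{t_0\})$ the convergence is smooth. On those where the limit is $X$, the set $\B$ is eventually empty and the flow consists of two smooth sheets.
\end{prop}
\begin{proof}
{\em Uniform convergence.} Take a bounded sequence of points of the flows, with times bounded away from $-1$, and let $\Phi$ be the backwards heat kernels centered at them. The monotonicity formula for $\theta^2$ and the bound $|\nabla W^i|\leq|z|+C|\nabla\theta|$ show that $\iint|\nabla W^i|^2\Phi\leq C$.

Let $\phi$ be a smooth function which equals $w^2$ for $|w|\leq1$, is at least $1$ elsewhere, and is constant for $|w|\geq2$. By the pigeonhole principle there are dyadic numbers $N_i$, tending to infinity as slowly as we like, with
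$$\iint_{\{N_i\leq|W^i|\leq2N_i\}}|\nabla W^i|^2\Phi\to0.$$
The monotonicity formula for $N_i^2\phi(W^i/N_i)$ now shows that $W^i\to0$ at the chosen points. Since $W^i$ solves the heat equation, also $\nabla W^i\to0$ in $L^2_{loc}$.

{\em The limit flow.} Let $\bar L_t$ be a limit Brakke flow. The flows are uniformly H\"older continuous in time as currents. So by (S4) and Brakke's inequality, $\bar L_t$ is continuous from the right at $t=-1$, and it is continuous at any time at which its limit from the left is $X$.

If $t_0=\infty$, then $H\to0$ and the limit is static. Otherwise $2(t-t_0)H-z^\perp\to0$ in $L^2_{loc}$. Up to a factor, this is the normal velocity of $|t-t_0|^{-1/2}L^i_t$. Hence $\bar L_t$ is self-similar on each side of $t_0$. This determines $\bar L_t$ for $t\leq t_0$, and for all $t$ if $t_0<-1$.

Suppose that $-1\leq t_0<t$. Then $(2(t-t_0))^{-1/2}\bar L_t$ is an integral varifold with $H=z^\perp$ which is asymptotic to $X$. It lies in $\{y'=0\}$, by the monotonicity formula for $|y'|^2$. Its tangent planes are Lagrangian, so they contain $\R^k$, and it splits as $\R^k\times\Gamma'$. By \cite{aa}, $\Gamma'$ is a network of geodesics of $e^{|z_n|^2}|dz_n|^2$.

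All edges make an angle at most $2\alpha_0$ with the real axis, so there are no triple junctions. Comparison with $X$ in the monotonicity formula shows that the density is less than two away from the origin, and at most two at the origin. If the origin is a vertex, then four rays issue from it and $\R^k\times\Gamma'=X$. Otherwise $\Gamma'$ consists of two disjoint complete graphs, and so $\Gamma'=\Gamma\cup-\Gamma$.

{\em Smoothness.} Where the limit is $X_{t-t_0}$ with $t>t_0$, apply (S1). Suppose that the limit is $X$ and that $t$ stays away from $t_0$. Since $|\nabla\beta|\leq|z|$ and $W^i\to0$, the function $\theta$ is locally within $o(1)$ of a uniformly Lipschitz function. By (S2), a point of $\B$ would produce a definite volume on which $|\theta|\leq\alpha_0/2$, which contradicts (S4). So $\B$ is empty, and (S1) applies separately to $\{\theta>0\}$ and $\{\theta<0\}$.
\end{proof}

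\begin{cor}\label{connected}
Let $U_i\subset\R^k$ be connected and let $t_1<t_2<0$. Suppose that for all choices of $\xi_i\in U_i$, Proposition \ref{zip} applies to a subsequence of $L^i_t-\xi_i$ with $t_0\in[t_1,t_2]$. If the closed case holds for one choice, then it holds for all.
\end{cor}
\begin{proof}
Fix $t\in(\max\{t_2,-1\},0)$ and a large $K$. For $i$ large and every $\xi\in U_i$, the set $\B\subset L^i_t$ either meets $B_K(\xi)$ or misses $B_{K+1}(\xi)$. These alternatives correspond to the closed and open cases, and each is an open condition on $\xi$.
\end{proof}

\subsection{Translators}
When $n\geq3$, a singular SLag cone can have density less than two. The next lemma excludes such cones in our situation.

\begin{lemm}\label{integer}
Suppose that $L^i_t$ converges to a Brakke flow on which $y'$ takes values in an affine line. Then the convergence is smooth, with multiplicity one, near every point of Gaussian density less than two.
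\end{lemm}
\begin{proof}
By \eqref{HV}, (S3), and a diagonal argument, every tangent flow of the limit is a sum of SLag cones. Their tangent planes contain a fixed $\R^{n-2}$, so the cones split off this factor. SLag cones in $\C^2$ are unions of planes. Hence the density is an integer, and (S1) applies.
\end{proof}

\begin{prop}\label{front}
Suppose that $L^i_{-1}$ converges to a translate of $X$ and that
$$\int_{L^i_{-1}}|y'-c_i-\theta b_i|^2d\mu=o(h_i^2),$$
where $b_i,c_i\in\R^k$ and $0<h_i=|b_i|\to0$. Then a subsequence of $h_i^{-1}L^i_{h_i^2t}$ converges smoothly, with multiplicity one, on $\C^n\times(-\infty,0)$ and near $(0,0)$. The limit is either empty or the product of $\R^{n-2}$ with a unit speed translator. On it, $y'=c+\theta b$ with $|b|=1$.
\end{prop}
\begin{proof}
By the monotonicity formula, $y'=c+\theta b$ on the limit Brakke flow. On a smooth limit this gives $H=-b^\perp$, and it shows that the directions of $\R^k$ orthogonal to $b$ are tangent. By Lemma \ref{integer}, it remains to exclude a point of density two.

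Suppose that there is one, and center the rescaled flows $\Sigma^i_\tau$ at the corresponding points, with $\tau=0$ as the initial time. Then $\Sigma_0^i\to X$ and
$$\int_0^{\tau_i}\|V\|^2d\tau\to0,\qquad\tau_i=2\log(1/h_i).$$
Fix a small $\nu$. Let $\sigma_i$ be the first time at which $\Sigma^i_\tau$ leaves $\O\cap\O_\nu$, or $\tau_i$ if that is earlier. We claim that
\begin{equation}\label{noloss}
\int_0^{\sigma_i}\|\nabla\theta\|^2d\tau\to0.
\end{equation}

On $\B$ we have
$$|\nabla\theta|\leq|V|+|z^\perp|\leq|V|+|x'|\,|\nabla y'|+\dist(z,\R^k).$$
Combine this with Proposition \ref{static} i), ii) and Lemma \ref{cone}. For $1\leq\tau\leq\sigma_i$ and $\|V\|\leq c_0$, we obtain
$$\|\nabla\theta\|^2\leq C\big(\|V\|^2+\|\nabla y'\|+e^{-\tau}+\nu^2\|\nabla\theta\|^2\big).$$
Here $e^{-\tau}$ accounts for the region $\langle z\rangle^2\geq e^\tau$. The same bound follows from \eqref{HV} when $\|V\|>c_0$, and the last term can be absorbed. The monotonicity formula for $|y'-c_i|^2$ gives
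$$\int_\tau^{\tau+1}\|\nabla y'\|^2\leq Ce^{\tau-\tau_i}.$$
Hence the part of \eqref{noloss} over $[N,\sigma_i-N]$ is at most $Ce^{-N/2}+o(1)$. The remaining two intervals have length at most $N$, and they contribute $o(1)$ by \eqref{HV}. This proves \eqref{noloss}.

By \eqref{evol}, the distribution of $\theta$ with respect to $\mu$ changes by $o(1)$ on $[0,\sigma_i]$. Apply (S3) at times within $o(1)$ of $\sigma_i$. We find that $\Sigma^i_{\sigma_i}$ subconverges to two cones with angles $\pm\alpha$, each of Gaussian area one. These cones are planes through the origin. On them $y'=\lim e^{\sigma_i/2}(c_i\pm\alpha b_i)$ is constant, and hence zero. So the planes are $P_\pm$, and $e^{\sigma_i/2}h_i\to0$. This contradicts the definition of $\sigma_i$.
\end{proof}

\section{Third Step: The motion of the planes}\label{third}

\subsection{Setup}
Let $(q,T)$ be a point of Gaussian density at least two, let $\Sigma_\tau$ be the rescaled flow centered there, and put $\eta(\tau)=\mu(\Sigma_\tau)-2\geq0$. Define a symmetric $k\times k$ matrix and a number by
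$$A_{jl}=\frac1{8\alpha}\int(\chi_+-\chi_-)(x_jy_l+x_ly_j)\,d\mu,\qquad\ell=\frac{w_+-w_-}{4\alpha}.$$
Here $\ell$ is defined when Proposition \ref{static} applies. Let $\bar a=\tr A/k$, let $a_{\max}$ be the largest eigenvalue of $A$, and put $A_0=A-\bar aI$.

\begin{defi}
We call $\tau$ an {\em $\e$-time} if, for some unitary coordinates and some $\alpha$, the following hold.
\begin{itemize}
\item[(T1)] $\Sigma_\tau\in\O$ and $\eta+\E\leq e^{-1/(10\e)}$.
\item[(T2)] $|G_\pm-P_\pm|\leq n\e$, $\bar a=\e$, and $|A_0|\leq\e/10$.
\item[(T3)] $|\ell|\leq e^{-13}$, and $\B\subset\Sigma_{\tau+10}$ has a point with $16\leq\e|z|^2\leq64$.
\end{itemize}
\end{defi}

We call $(q,T)$ a {\em definite double point} if near it the flow consists of two smooth sheets, whose tangent planes are the graphs of symmetric matrices $S_\pm$ with $S_+-S_->0$. Such a point is transverse and has indices $0$ and $n$. Put $\varrho(\tau,\e)=\frac1{10}\e^{-1/2}e^{-\tau/2}$.

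\subsection{Main result}

\begin{thm}\label{stage}
If $\tau_0$ is an $\e$-time and $\e$ is small enough, then one of the following holds.
\begin{itemize}
\item[a)] $(q,T)$ is a definite double point, and $(p,T)$ is regular whenever $|p-q|\leq\varrho(\tau_0,\e)$.
\item[b)] There is an $\e'$-time $\tau_0'\geq\tau_0+1/\e$ with $0.4\e\leq\e'\leq0.5\e$. Its coordinates and its $\alpha$ differ from those of $\tau_0$ by $O(\e)$, and it has $|A_0|=o(\e)$. Moreover, $\Sigma_\tau$ is within $o(1)$ of $X$ for $\tau_0\leq\tau\leq\tau_0'$, and $(p,T)$ is regular whenever $\varrho(\tau_0',\e')\leq|p-q|\leq\varrho(\tau_0,\e)$.
\end{itemize}
\end{thm}

It is enough to prove this along a subsequence of any sequence of flows with $\e\to0$. We omit the index, and $o(1)$ refers to this sequence. The constant $C_1$ below will be fixed during the proof.

\subsection{Quiet times}
Local area bounds give $\int_\tau^{\tau+1}\int_{B_r}|H|^2d\H^n\leq Cr^{2n}$ for $r\geq1$. Split $\V$ at radius $1/\e$ and use $\eta'=-\|V\|^2$. We find that
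\begin{equation}\label{smallV}
\eta(\tau_0)\leq e^{-1/(10\e)}\quad\Longrightarrow\quad\int_{\tau_0}^{\tau_0+2e^{3/\e}}\V\,d\tau\leq e^{-1/(11\e)}.
\end{equation}
Call a time {\em quiet} if $\E\leq e^{-1/(25\e)}$. By \eqref{HV}, every unit interval in the range of \eqref{smallV} contains a quiet time. By \eqref{evol}, $G_\pm$ and the measure $\Sigma_\tau$ change by $O(e^{-c/\e})$ on any subinterval of length at most $1/\e$.

We will work under the assumptions
\begin{equation}\label{boot}
\Sigma_\tau\in\O,\qquad|G_\pm-P_\pm|\leq C_1\e,\qquad\e/4\leq A\leq2\e.
\end{equation}
Suppose that in addition $\E\leq C\e^{10}$. Then Proposition \ref{static} gives $\Sigma_\tau\to X$ and $\theta_\pm=\pm\alpha+O(\e)$. It also gives
\begin{equation}\label{rows}
|B_j|+|D_j|=O(\e),\qquad D_{jl}=A_{jl}+O(\e^2)\qquad(j,l\leq k).
\end{equation}

\begin{lemm}\label{quiet}
Let $\sigma$ be a quiet time at which \eqref{boot} and (T3) hold. Normalize the flow so that $L_{-1}=\Sigma_\sigma$ and $(q,T)=(0,0)$. Let $|p|\leq\frac1{10}\e^{-1/2}$, and let $\xi$ be the projection of $p$ to the axis.
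\begin{itemize}
\item[i)] If $|p-\xi|\to\infty$, then $L_t-p$ subconverges smoothly to a translate of $P_+$, a translate of $P_-$, or the empty set.
\item[ii)] Proposition \ref{zip} applies to $L_t-\xi$, with
$$t_0=\lim\big(\ell-\tfrac12\xi\cdot A\xi\big).$$
The closed case holds whenever $t_0<0$.
\item[iii)] If $|p-\xi|$ is bounded and $\e|\xi|^2$ is bounded below, then Proposition \ref{front} applies with center $(p,t)$, for any $t\in[-1/2,0]$, and with $b=A\xi$.
\end{itemize}
\end{lemm}
\begin{proof}
On the ball of radius $\frac15\e^{-1/2}$, the density of $\mu$ is at least $ce^{-1/(100\e)}$. So on this ball the estimates of Proposition \ref{static} hold for $\H^n$, with errors $O(e^{-c/\e})$. In the same ball, $\Pi_\pm$ is within $O(\e^{1/2})$ of $P_\pm$. Thus $L_{-1}-p$ is within $o(1)$ of $X-p$, and i) follows from (S1).

By \eqref{rows}, in the Gaussian $L^2$ norm centered at $\xi$,
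$$y'=\mathrm{const}+\theta A\xi+O(\e).$$
This proves iii). Locally in measure near $\xi$, we also have $w=\mathrm{const}+2\ell\theta+o(1)$. Therefore, at $t=-1$,
$$\beta_\xi+2(t-t_0)\theta=w-\xi\cdot y'-2t_0\theta=\mathrm{const}+(2\ell-\xi\cdot A\xi-2t_0)\theta+o(1).$$
This gives the first claim of ii).

The point provided by (T3) occurs at time $t=-e^{-10}$. By i), it lies at bounded distance from some $\xi$ on the axis, and this $\xi$ has $t_0\leq e^{-13}-2e^{-10}<t$. So the closed case holds there. Since $k\geq2$, the sets $\{\ell-\frac12\xi\cdot A\xi\leq-c\}$ are connected, and Corollary \ref{connected} completes the proof.
\end{proof}

\begin{lemm}\label{definite}
Suppose that \eqref{boot} and $\eta\leq e^{-1/(10\e)}$ hold at time $\sigma$. Suppose that, in the normalization above, Proposition \ref{zip} applies to $L_t$ with $t_0>0$. Then $(q,T)$ is a definite double point when $\e$ is small.
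\end{lemm}
\begin{proof}
Up to time $0$, the flow near the origin consists of two sheets with bounded curvature. Both pass through $(0,0)$, because the density there is at least two. Their tangent planes at $(0,0)$ are within $O(e^{-c/\e})$ of $G_\pm(\sigma+1/\e)$, and hence of $G_\pm(\sigma)$. Thus
$$S_+-S_-=\begin{pmatrix}2\alpha A+O(\e^2)&O(\e)\\O(\e)&2\tan\alpha+O(\e)\end{pmatrix}>0.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{stage}}
Let $[\tau_0,\tau_1]$ be the maximal interval on which \eqref{boot} holds, $\bar a\geq0.4\e$, and $\tau\leq\tau_0+e^{3/\e}$. Choose quiet times $\tau_0=\sigma_0<\sigma_1<\cdots$ in it, with gaps between $1$ and $2$, the last being within $2$ of $\tau_1$. Then $\Sigma_\tau\to X$ uniformly on $[\tau_0,\tau_1]$.

Suppose that (T3) holds at $\sigma_j$. The uniform convergence in Proposition \ref{zip}, with $\xi=0$, gives
$$\ell(\sigma_{j+1})=e^{\sigma_{j+1}-\sigma_j}\ell(\sigma_j)+o(1).$$
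If $|\ell(\sigma_j)|\leq e^{-16}$, then this and Lemma \ref{quiet} ii) give (T3) at $\sigma_{j+1}$. Lemma \ref{quiet} also shows that $(p,T)$ is regular for
$$\varrho(\sigma_j,\e)/10\leq|p-q|\leq\varrho(\sigma_j,\e).$$
Consecutive annuli of this form overlap.

\smallskip
\noindent{\bf Case 1:} $\max_j|\ell(\sigma_j)|$ does not tend to zero. Take the first $j$ for which $|\ell(\sigma_j)|$ exceeds a small fixed number. Then (T3) holds at $\sigma_j$, and we may assume that $\ell(\sigma_j)\to\ell_\infty\neq0$.

If $\ell_\infty<0$, then the closed case holds at $\xi=0$. So the density at $(q,T)$ is at most one, which is false. If $\ell_\infty>0$, then $(q,T)$ is a definite double point by Lemma \ref{definite}. The points with $|p-q|\leq\varrho(\sigma_j,\e)$ are regular, by Lemma \ref{quiet} ii) if $\e|\xi|^2\to0$, and by i) and iii) otherwise. Hence a) holds.

\smallskip
\noindent{\bf Case 2:} $\max_j|\ell(\sigma_j)|\to0$. Then (T3) holds at every $\sigma_j$. We prove b) in three steps.

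\smallskip
{\em A lower bound for $\E$.} Let $\tau_0+10\leq\tau\leq\tau_1$, and apply Lemma \ref{quiet} at a time $\sigma_j\in[\tau-12,\tau-10]$. For any fixed $\nu>0$, let $\xi$ be a top eigenvector of $A$ with $|\xi|^2=(2+\nu)/a_{\max}$. Near $\xi$, the surface $\Sigma_\tau$ is smoothly close to $X_{\nu/2}$. Hence $\mu(\B)\geq c\,e^{-(|\xi|+C)^2/4}$, and Proposition \ref{static} i) gives
\begin{equation}\label{lower}
\log\frac1\E\leq\frac{1+o(1)}{2a_{\max}}.
\end{equation}

\smallskip
{\em The equation for $A$.} Call $\tau\in[\tau_0+1/\e,\tau_1]$ {\em good} if $\V\leq\e^{10}\E$. By \eqref{HV} and \eqref{smallV}, the other times contribute $O(e^{-c/\e})$ to $\int\E\,d\tau$. By Corollary \ref{drift}, they contribute $O(e^{-c/\e})$ to the variation of $G_\pm$ and $A$.

At a good time, $\E\leq C\e^{10}$ by \eqref{HV}, so \eqref{rows} holds. By Proposition \ref{static} ii), the measure $\chi_+'|\nabla\theta|^2\mu$ has mass $(1+o(1))\E/2\alpha$. Let $\pi$ be this measure, normalized to have mass one. For any fixed $\nu>0$, the bound $|\nabla\theta|\leq|V|+|z|$ gives
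$$\int_{\{|z|^2\geq(4+\nu)\log(1/\E)\}}\langle z\rangle^2(1+|\nabla\theta|^2)\,d\mu=o(\E).$$
With \eqref{lower}, this implies
\begin{equation}\label{moment}
\int_\B\langle z\rangle^2|\nabla\theta|^2d\mu\leq\frac{C\E}{\e},\qquad\int|x'|^2d\pi\leq(4+o(1))\log\frac1\E\leq\frac{2+o(1)}{a_{\max}}.
\end{equation}

By Lemma \ref{cone}, $\dist(z,\R^k)=o(\langle z\rangle)$ on $\B\cap B_{1/\e}$. So Proposition \ref{static} i) gives
\begin{equation}\label{offaxis}
\int_\B|\nabla\theta|\big(\dist(z,\R^k)+\e\langle z\rangle\big)d\mu=o(\E).
\end{equation}
For $j\leq k$, the definition of $v$ and \eqref{rows} show that on $\B\cap B_{1/\e}$,
$$\nabla y_j=\big((Ax')_j+o(\e)\langle z\rangle\big)\nabla\theta+\nabla v_j+O(\e).$$
Proposition \ref{static} iii) gives $\|\nabla v_j\|\leq C\e\,\E^{1/2}$. Using \eqref{moment} and \eqref{offaxis}, we conclude that for $j,l\leq k$,
\begin{equation}\label{key}
\int x_l\,\nabla\chi_+\cdot\nabla y_j\,d\mu=\frac{\E}{2\alpha}\Big(\int x_l(Ax')_j\,d\pi+o(1)\Big).
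\end{equation}

We use \eqref{key} twice. First, $\nabla\beta=2\nabla\theta+2JV$, and also
$$\nabla\beta=\sum_{j\leq k}x_j\nabla y_j+O(\dist(z,\R^k)).$$
Pairing both expressions with $\nabla\chi_+$ gives
\begin{equation}\label{two}
\int x'\cdot Ax'\,d\pi=2+o(1).
\end{equation}
Second, apply Corollary \ref{drift} with $\frac12z\cdot Sz=x_jy_l+x_ly_j$. In this case
$$[S,\Pi_\pm]z=x_j\partial_{y_l}+x_l\partial_{y_j}+O\big(|y'|+\e|z|\big),$$
and therefore
\begin{equation}\label{ode}
\frac{dA_{jl}}{d\tau}=-\frac{\E}{8\alpha^2}\Big(\int\big(x_j(Ax')_l+x_l(Ax')_j\big)d\pi+o(1)\Big).
\end{equation}

Since $x'\cdot Ax'\leq a_{\max}|x'|^2$, \eqref{moment} and \eqref{two} show that
\begin{equation}\label{sharp}
\log\frac1\E=\frac{1+o(1)}{2a_{\max}}\quad\mbox{at good times.}
\end{equation}
By the Cauchy-Schwarz inequality, they also show that
\begin{equation}\label{cs}
\int|Ax'|^2d\pi\geq\frac{\big(\int x'\cdot Ax'\,d\pi\big)^2}{\int|x'|^2d\pi}\geq(2-o(1))\,a_{\max}.
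\end{equation}

\smallskip
{\em Integration.} Use $s=(2k\alpha^2)^{-1}\int_{\tau_0}^\tau\E$ as the parameter. At good times, \eqref{two}, \eqref{ode}, and \eqref{cs} give
$$\frac{d\bar a}{ds}=-1+o(1),\qquad\frac{d}{ds}\frac{|A_0|^2}{2}\leq-k(a_{\max}-\bar a)+o(\e)\leq-|A_0|+o(\e).$$
The last inequality holds because $A_0$ is trace free. Hence, on all of $[\tau_0,\tau_1]$,
\begin{equation}\label{solved}
\bar a=\e-s+o(\e),\qquad|A_0|\leq\max\{|A_0(\tau_0)|-s,0\}+o(\e).
\end{equation}

In particular $s\leq\e$. By Corollary \ref{drift}, $G_\pm$ moves by at most $C'\e$, where $C'$ does not depend on $C_1$. We fix $C_1=C'+2n$. Then \eqref{boot} cannot fail at $\tau_1$. By \eqref{lower}, $\tau_1<\tau_0+e^{3/\e}$. So $\bar a(\tau_1)=0.4\e$, and by \eqref{solved} there is a good time $\tau_0'$ with $0.44\e\leq\bar a\leq0.46\e$ and $|A_0|=o(\e)$.

It remains to adjust the coordinates at $\tau_0'$. An element $K+iY$ of $\mathfrak u(n)$ changes the graph of $S$ by $Y+SYS+[K,S]$ to first order. So a unitary map $I+O(\e)$ and a change of $\alpha$ by $O(\e)$ bring $\Pi_\pm$ to the graphs of
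$$\pm\,\mathrm{diag}(\alpha A,\tan\alpha)+O(\e^2),$$
and they change $A$ by $O(\e^2)$. This gives (T2), with $\e'$ the new value of $\bar a$. Condition (T1) follows from \eqref{sharp} and the bound $\eta\leq C\E^{1/2}$. Condition (T3) follows from Lemma \ref{quiet} ii) at a time $\sigma_j\in[\tau_0'-3,\tau_0'-1]$. Hence b) holds.\qed

\section{Main Theorem}\label{last}

Let $L_0$ be $L^\e$, or a Hamiltonian perturbation of it which is small enough for Lemma \ref{initial} to hold. Let $[0,T^*)$ be the maximal interval of existence of its flow. The bounds \eqref{standing} hold for $t\leq2\e$, by the maximum principle and the monotonicity formula.

\begin{lemm}\label{start}
Let $\e$ be small, and let $(q,T)$ have density at least two, where $0<T\leq\min\{T^*,2\e\}$. Then $T<2\e$, and one of the following holds.
\begin{itemize}
\item[a)] $(q,T)$ is a definite double point, and every point is regular at time $T$.
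\item[b)] $\tau_0=-\log T$ is an $\e'$-time with $\e/2\leq\e'\leq2\e$, and $(p,T)$ is regular whenever $|p-q|\geq\varrho(\tau_0,\e')$.
\end{itemize}
\end{lemm}
\begin{proof}
Consider a sequence with $\e\to0$ and $T/\e\to T_\infty$. Let $p$ be any points, with $x'(p)\to a$, and take a limit of $T^{-1/2}(L_0-p)$. If this limit is not $X$, then Lemma \ref{initial} iii) and Lemma \ref{integer} show that $(p,T)$ is regular, with density at most one. If the limit is $X$ and $a\neq0$, then $u_1(a)\geq0$, and so $\nabla u_1(a)\neq0$. The same conclusion then follows from Proposition \ref{front}, with $b=-T^{-1/2}\nabla u(x'(p))$.

Thus $q\to0$, and the same is true of any singular points. By Lemma \ref{initial} iv), Proposition \ref{zip} applies to the flow dilated by $T^{-1/2}$, with
$$t_0=u_1(a)/T_\infty-1.$$
This holds about every point of the axis if $T_\infty>0$. If $T_\infty=0$, it holds with $t_0=\infty$ about every point with $a=0$ at which the limit is $X$. When $T_\infty\geq1$, the closed case holds wherever $u_1(a)<0$. By Corollary \ref{connected}, it then holds wherever $t_0<0$. So if $T_\infty>1$, the density at $(q,T)$ is at most one. Hence $T_\infty\leq1$.

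Now use Lemma \ref{initial} ii). It gives $\eta(\tau_0)\leq e^{-1/(6\e)}$. Since $\eta\geq0$, both sheets pass within $C\sqrt T\,e^{-1/(12\e)}$ of $q$. It follows that (T2) holds with $\e'=(1+o(1))\e$.

If $T_\infty<1$, then $t_0>0$ at $a=0$, and Proposition \ref{zip} and Lemma \ref{definite} give a). If $T_\infty=1$, then (T1) follows from Lemma \ref{initial} i) and ii). Moreover $\ell\to0$, and the closed case gives the rest of (T3). Since $\varrho(\tau_0,\e')\to1/10$, b) holds.
\end{proof}

\begin{proof}[Proof of Theorem A]
Take $L=L^\e$ with $\e$ small.

\smallskip
\noindent{\bf Proof of i):} The number of double points modulo two is invariant under regular homotopy, so no $L_t$ is embedded. By upper semicontinuity of the density, there is a point $(q,T)$ of density at least two with $T=\min\{T^*,2\e\}$. Lemma \ref{start} gives $T=T^*<2\e$. So some point is singular at time $T$, and case b) of that lemma holds.

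Now apply Theorem \ref{stage} repeatedly. Case a) never occurs, because it would make every point regular at time $T$. We obtain $\e_j$-times $\tau_j\to\infty$, with $\e_j$ decreasing geometrically and $\varrho(\tau_j,\e_j)\to0$. Therefore $q$ is the only singular point. The changes in the coordinates and in $\alpha$ are summable, with sum $O(\e)$. So $\Sigma_\tau\to X$, in the limiting coordinates and for the limiting $\alpha$.

\smallskip
\noindent{\bf Proof of ii):} Let $p$ be a multiple point of $L_t$ with $0<t<T$. Apply Lemma \ref{start} and Theorem \ref{stage} with center $(p,t)$. Suppose that case b) always occurred. Then the sheets through $p$ would have angles $\pm\alpha$, while by (T3) points of $\B$ would accumulate at $(p,t)$. This is impossible for a smooth flow. So every multiple point is a definite double point. These are transverse, so their number is constant in $t$, and it equals one.

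\smallskip
\noindent{\bf Proof of iii):} By \eqref{solved}, $A=(1+o(1))\bar aI$ as $\tau\to\infty$. By \eqref{lower}, \eqref{sharp}, and \eqref{solved}, the time that $\bar a$ takes to fall from $(1+\nu)a$ to $a$ lies between
$$\exp\frac{1-o(1)}{2(1+\nu)a}\qquad\mbox{and}\qquad\exp\frac{1+o(1)}{2a}.$$
Hence $\bar a=(1+o(1))/(2\log\tau)$. Put
$$R=\sqrt{2/\bar a}=(2+o(1))\sqrt{\log\tau}.$$

Apply Lemma \ref{quiet} at a quiet time in $[\tau-12,\tau-10]$. Let $\xi\in\R^k$ with $|\xi|/R\to c\leq2$. If $c<1$, then near $\xi$ the surface $\Sigma_\tau$ consists of two smooth sheets which miss $\B$. If $c>1$, then near $\xi$ it is smoothly close to $X_{c^2-1}$. Moreover $\B\cap B_{3R}$ stays at bounded distance from the axis. This proves the formula for the distance.

Fix a large $K$, and consider the projection
$$\Sigma_\tau\cap\{|x'|\leq2R,\ |x_n|\leq K,\ |y|\leq K\}\longrightarrow\{|x'|\leq2R,\ |x_n|\leq K\}.$$
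The set on the left does not reach $|y|=K$, and $\theta$ does not vanish where $|x_n|=K$. Suppose that the projection had no critical point. Then it would be a trivial covering. On each sheet, the signs of $\theta$ at $x_n=K$ and at $x_n=-K$ would be independent of $x'$. But these signs agree at $x'=0$ and differ at $|x'|=2R$.

So there is a critical point, and it satisfies $|x'|/R\to1$. Let $p_t\in L_t$ be the corresponding point. By Lemma \ref{quiet} iii), Proposition \ref{front} applies at $(p_t,t)$. In the original units its scale is
$$(1+o(1))\,\bar aR\sqrt{T-t}=(1+o(1))\sqrt{(T-t)/l(t)}.$$
A plane on which $y'=c+\theta b$ contains the axis, and so it is a graph over $\R^n$. The tangent plane of the limit at the origin is not such a graph. Hence the limit is not flat.

\smallskip
\noindent{\bf Proof of iv):} Away from $q$, $L_t$ converges smoothly to a limit $L_T$. By Lemma \ref{quiet} and the proof of Lemma \ref{start}, near each of its points $L_T\setminus\{q\}$ is, at a suitable scale, $C^1$-close to a translate of $P_+$, $P_-$, or $X_1$. So, in the original coordinates, all of its tangent planes are graphs over $\R^n$ with slope at most $1/2$.

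Take $q$ as origin. Near $q$ we also have $|y|\leq|x|/2$ on $L_T$. Hence, near $q$, $L_T\setminus\{q\}$ is a double cover of a punctured ball in $\R^n$. Since $n\geq3$, this cover is trivial, and each sheet extends across $q$ as a Lipschitz graph. Separate the two sheets at $q$. Every component of the resulting closed Lagrangian then lifts to an entire graph $y=\nabla F$ with $|D^2F|\leq1/2$, in the operator norm.

The slice of $L_T$ over a point with $u_1<0$ is a single closed curve, so there is only one component. It is homologous to $L$, and hence to the torus $\{y=0\}$. Therefore $\nabla F$ is periodic.

By \cite{cch}, the flow $\partial_tF=\sum_j\arctan\lambda_j(D^2F)$ starting from such an $F$ has a solution for all $t>T$. This solution is smooth, preserves the Hessian bound, and satisfies $|D^jF|^2\leq C_j(t-T)^{2-j}$ for $j\geq3$. Its gradient attains the initial value continuously. If we construct it from mollifications of $F$, then $\nabla F$ stays periodic. The components of $\nabla F$ solve a linear uniformly parabolic equation on a torus, so they converge to constants. Thus the flow converges smoothly to a flat SLag $\{y=\mathrm{const}\}$.
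\end{proof}

\section{Appendix}

Let
$$\T=\{(m(s)-\zeta^2/2-is,\ \zeta\gamma(s))\}\subset\C^2.$$
This is the embedded Joyce-Lee-Tsui translator \cite[Corollary I]{jlt}.

\begin{lemm}\label{initial}
As $\e\to0$, the following hold for $L=L^\e$.
\begin{itemize}
\item[i)] $L$ is an immersed Lagrangian with exactly one double point, and its curvature is $O(1/\e)$. It satisfies $|\theta|\leq\alpha+o(1)$ and the area bounds in \eqref{standing}. On the lift of $L$, $\beta$ takes values in a fixed circle.
\item[ii)] $L\cap B_1$ consists of two graphs, with $C^2$ norm at most $e^{-1/(5\e)}$, over the planes $y=\pm(\alpha\e x',x_n\tan\alpha)$.
\item[iii)] Let $r\leq2\sqrt\e$ and $x'(p)\to a$. Then $r^{-1}(L-p)$ subconverges to a limit on which $y'$ takes values in an affine line. Either this limit has Gaussian area less than two, or it equals $X$. In the second case $u_1(a)\geq0$ and $\nabla u(x'(p))=o(r)$, and
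$$y'=-\theta\nabla u(x'(p))+o(\e)$$
at distance $o(1)$ from $p$.
\item[iv)] If $\xi\to a$ in $\R^k$, then $\e^{-1/2}(L-\xi)\to X_{-u_1(a)}$. If also $|p-\xi|=o(\sqrt\e)$, then
$$\beta_p=\mathrm{const}+2u(\xi)\theta+o(\e)$$
at distance $O(\sqrt\e)$ from $p$.
\end{itemize}
The same statements hold for all sufficiently small Hamiltonian perturbations of $L^\e$.
\end{lemm}
\begin{proof}
{\em The primitive and the angle.} The equation in \eqref{model} defines a smooth hypersurface in the variables $(x',s,\zeta)$, because $0$ is a regular value of $u$. By \eqref{gamma}, $\mathrm{Im}(\bar\gamma\gamma')=-1$. It follows that $N^\e$ is an exact Lagrangian, with
\begin{equation}\label{beta}
\beta=x'\cdot y'+2su(x')-2h^2\int_0^sm.
\end{equation}
The integral converges as $s\to\pm\alpha$, and the same formula with $s=\pm\alpha$ holds on the two tori. So the periods of $\beta$ on the lift of $L$ are those of the grid of lines in the $z_n$-plane. They are multiples of a fixed number.

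Put $Q=I-isD^2u$ and $\varsigma=h^{-2}\nabla u\cdot Q^{-1}\nabla u$. Wedging $dz_1\wedge\dots\wedge dz_n$ with the differential of the equation in \eqref{model} gives, up to a fixed sign,
$$e^{is}\kappa\det Q\,\Big[\frac{\zeta^2}{\kappa^2}+h^2(m'+i)(m'-i\varsigma)\Big]\,dx'\wedge ds\wedge d\zeta.$$
If $m'$ and $\zeta/h$ stay bounded, then $u=O(h^2)$, and so $\varsigma\to1$. Hence in all cases the bracket is nonzero and its argument tends to zero. So $N^\e$ is immersed and $\theta=s+o(1)$. This gives the formula for $y'$ in iii) and, with \eqref{beta}, the formula for $\beta_p$ in iv).

If $z_n\neq0$, then $z_n$ determines $(s,\zeta)$. If $z_n=0$, then $x'$ determines $s$ up to sign, and $y'$ determines the sign unless $\nabla u=0$. So the only double point is the origin.

\smallskip
{\em Local geometry.} Put $d=h+|\zeta|$. Suppose first that $m(s)$ is large. Use $\rho=\mathrm{Re}\,\gamma(s)$ as the parameter, so that the equation in \eqref{model} becomes
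$$u(x')=h^2m-x_n^2/2\rho^2.$$
The derivative of the right-hand side in $\rho$ has size at least $cd^2/|\rho|$. By \eqref{gamma}, the functions $s\mp\alpha$ and $\mathrm{Im}\,\gamma/\rho\mp\tan\alpha$ are $O(m^Ce^{-m})$, together with their derivatives in $\rho$. Implicit differentiation therefore shows that $N^\e$ is a graph over one of the two tori, and that the $j$-th derivatives of the graph function are $O(d^{1-j}m^Ce^{-m})$.

In $B_1$ we have $m\geq u/h^2\geq1/(4\e)$, and this proves ii). For $2\leq|x_n|\leq3$ we have $m\geq c/\e$, and this justifies the gluing in Section \ref{defL}.

Suppose next that $m(s)\leq K$, and dilate by $1/d$. If $\zeta/h$ is bounded, then \eqref{model} converges smoothly to $\R^{n-2}\times\T$, up to a similarity. If $|\zeta|/h\to\infty$, then it converges smoothly to a translate of $X_{1/2}$. The region $\{m\leq K\}$ lies in
$$\big\{u\leq Kh^2,\ |z_n|\leq C_K(h+|u|^{1/2})\big\},$$
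and $d$ is comparable to $h+|u|^{1/2}$ on it. Since $|\nabla u|\leq Ch$, its volume in a ball of radius $r\geq d$ centered on it is at most $C_Kr^k(d+\sqrt{hr})$.

These descriptions give the curvature and area bounds in i), and the convergence in iv). They also show that a limit in iii) is one of the following: empty; a tangent plane of one of the models; a sum of translates of $P_+$ and $P_-$; or similar to $X_1$ or to $\R^{n-2}\times\T$. The last two are time slices of flows which tend to $X$ backwards in time, after rescaling in the second case. They are not self-shrinkers, so the monotonicity formula shows that their Gaussian areas are less than two. Finally, if the limit is $X$, then $u_1(a)\geq0$, and the heights $\mp\alpha\nabla u$ of the two sheets differ by $o(r)$.
\end{proof}

\end{document}
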